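# The exact approximation threshold of bounded-degree Max 2-CSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d\ge 3$, the approximation threshold of Max 2-CSP with maximum degree $d$ is exactly $d/2$, unless $\mathsf{NP}\subseteq\mathsf{BPP}$. The lower bound holds for satisfiable instances of $d$-regular Label Cover. Previously the threshold was known to lie between $d/2-o(d)$ and $(d+1)/2$, and the lower bound required large $d$ and had imperfect completeness. We also obtain the exact lower bound by a deterministic quasi-polynomial-time reduction. Both reductions produce instances that are either satisfiable or such that every assignment satisfies little more than a forest of constraints.

## 1. Introduction

A *2-CSP instance* consists of a graph, a finite alphabet for each vertex, and a binary relation for each edge, all listed explicitly. Its *value* is the largest fraction of edges that one assignment satisfies. It is a *Label Cover* instance if the graph is bipartite and each relation is a function from left labels to right labels.

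### Previous results

For instances of maximum degree $d$, the following was known.

- Laekhanukit [Lae14] proved hardness of approximation within $\Omega(d/\log d)$.
- Lee and Manurangsi [LM24] gave a $(d+1)/2$-approximation. For $d\ge d_0(\varepsilon)$, they proved hardness within $(1/2-\varepsilon)d$ under the Unique Games Conjecture, and within $(1/3-\varepsilon)d$ without it.
- Minzer and Zheng [MZ24, Theorem 1.5] proved hardness within $(1/2-\varepsilon)d$ for $d\ge d_0(\varepsilon)$ without the conjecture. To our knowledge this is the best previous bound. The recently announced proof of the conjecture [Ope26], combined with [LM24], gives the same bound.

These results leave a gap of $o(d)$ and do not determine the threshold for any particular $d\ge3$. The lower bounds have imperfect completeness and use randomized reductions. Lee and Manurangsi asked for a derandomization.

### New results

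**Theorem 1.** *Fix $d\ge3$ and $\varepsilon>0$. Max 2-CSP of maximum degree $d$ has a deterministic polynomial-time $d/2$-approximation. Even on satisfiable $d$-regular Label Cover instances:*

1. *There is no randomized polynomial-time $(d/2-\varepsilon)$-approximation unless $\mathsf{NP}\subseteq\mathsf{BPP}$. This holds for an alphabet size depending only on $d$ and $\varepsilon$.*
2. *There is no deterministic quasi-polynomial-time $(d/2-\varepsilon)$-approximation unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{(\log n)^{O(1)}})$.*

For example, the threshold on cubic graphs is $3/2$. The algorithm is a small modification of the one in [LM24]. The main contribution is the lower bound, which follows from a structural theorem.

A *lift* of a graph $B$ has vertex set $V(B)\times\Omega$ for a finite set $\Omega$. For each edge $hh'$ of $B$, it has a perfect matching between $\{h\}\times\Omega$ and $\{h'\}\times\Omega$.

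**Theorem 2.** *Fix a finite simple graph $B$ with at least one edge, and $\varepsilon\in(0,1)$. There is a reduction from 3SAT formulas $\varphi$ to 2-CSP instances whose graph $G$ is a lift of $B$, such that:*

- *(Completeness) If $\varphi$ is satisfiable, the instance has value $1$.*
- *(Soundness) If $\varphi$ is unsatisfiable, then for every assignment the set of satisfied edges becomes a forest after deleting at most $\varepsilon|V(G)|$ edges.*

*If $B$ is bipartite, the output can be taken to be a Label Cover instance. The reduction can be carried out in either of two ways:*

- *(a) In randomized polynomial time, with constant alphabet size. Completeness always holds, and soundness holds with probability at least $2/3$.*
- *(b) In deterministic time $2^{(\log n)^{O(1)}}$, where $n$ is the size of $\varphi$.*

**Corollary 3.** *Fix $\varepsilon>0$. The following problems are NP-hard under both kinds of reduction in Theorem 2.*

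1. *For any fixed $d_1,d_2\ge2$, distinguishing $(d_1,d_2)$-biregular Label Cover instances of value $1$ from those of value at most $1/d_1+1/d_2+\varepsilon$, provided this number is less than $1$. The constant $1/d_1+1/d_2$ is optimal.*
2. *For any fixed $p\ge5$, approximating Maximum Independent Set within $\lfloor p^2/4\rfloor/p-\varepsilon$ on graphs with no induced $K_{1,p}$.*

For the second problem, the previous hardness factors for large $p$ were $(1/4-o(1))p$ under randomized reductions [LM24, MZ24] and $(1/8-o(1))p$ under deterministic polynomial-time reductions [HMW+26]. Ratio $(1/4+o(1))p$ is achievable [HM26, HMW+26].

We do not obtain hardness under $\mathsf P\ne\mathsf{NP}$ alone. Section 5.4 shows that this would follow from a form of the Projection Games Conjecture.

### Method

Earlier proofs, following Trevisan [Tre01], subsample a dense instance and take a union bound over assignments. To reach the constant $1/2$ they need a near-optimal tradeoff between soundness and alphabet size. Our proofs do not count assignments. The only hardness results they use are the PCP theorem and parallel repetition.

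We divide the edges into many ordered *levels*. Each level tests its own two-prover game, while all earlier levels act as equality constraints for that game. Once the satisfied edges of the earlier levels contain noticeably more than a forest, they form very large components. On these components the answers to the next game come from short lists, so few of its tests can pass. High girth limits the number of cycles gained while the components are becoming large.

The product of games is reminiscent of multilayered PCPs [DGKR05]. The derandomization combines an explicit expander with a constant-size random object, in the spirit of [CRVW02, DMOZ23].

## 2. The algorithm, and consequences of Theorem 2

**Proposition 4.** *Let $\theta\in(0,1]$ be a fixed rational. Suppose every edge $uv$ satisfies $1/\deg u+1/\deg v\ge\theta$. Then an assignment of value at least $\theta\cdot\mathrm{OPT}$ can be found in deterministic polynomial time.*

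*Proof.* For each edge $e=uv$, scale the pair $(1/\deg u,\,1/\deg v)$ down to a pair $(y_{e,u},y_{e,v})$ with sum $\theta$. Then $y$ is a fractional matching in the bipartite edge–vertex incidence graph. In polynomial time, write $y$ as a convex combination of integral matchings.

Each matching selects a set $F$ of edges and assigns distinct endpoints to them. So each component of $F$ has at most as many edges as vertices, and hence at most one cycle. The instance restricted to $F$ can therefore be solved exactly. In each component, try all labels of one vertex on the cycle, if there is a cycle, and use dynamic programming on the remaining forest.

Under the convex combination, every edge belongs to $F$ with probability $\theta$. Thus some $F$ contains at least a $\theta$ fraction of the edges satisfied by an optimal assignment. Return the best assignment found. ∎

*Proof of Theorem 1 and Corollary 3, given Theorem 2.* Proposition 4 with $\theta=2/d$ gives the algorithm. With $\theta=1/d_1+1/d_2$ it gives the optimality claim.

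Apply Theorem 2 to the complete bipartite graph with left degree $d_1$ and right degree $d_2$. Its lifts satisfy $|V|/|E|=1/d_1+1/d_2\le 1$. In the soundness case, an assignment satisfies at most $(1+\varepsilon)|V|$ edges. This proves Corollary 3(1). Taking $d_1=d_2=d$ and decreasing $\varepsilon$ proves the lower bounds in Theorem 1.

For Corollary 3(2), take $d_1=\lfloor p/2\rfloor$ and $d_2=\lceil p/2\rceil$, and use the FGLSS graph as in [DFRR23, LM24]. It has a vertex for each constraint and each pair of labels satisfying that constraint. Two vertices are adjacent if they give different labels to a common variable. Its independence number is the maximum number of simultaneously satisfiable constraints. Every neighborhood is covered by $d_1+d_2-1=p-1$ cliques, so there is no induced $K_{1,p}$. The gap tends to $d_1d_2/(d_1+d_2)=\lfloor p^2/4\rfloor/p$. ∎

The rest of the paper proves Theorem 2.

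## 3. Tools

### 3.1 Games

A *game* $\mathcal G$ consists of a finite set $X$, permutations $\rho_1,\dots,\rho_D$ of $X$, alphabets $\Sigma,\Sigma'$, and maps $\pi_{x,q}:\Sigma\to\Sigma'$ for $x\in X$ and $q\in[D]$. We call $D$ its *degree* and $q$ a *query*. Its value is

$$\operatorname{val}(\mathcal G)=\max_{A:X\to\Sigma,\ A':X\to\Sigma'}\ \Pr_{x,q}\big[\pi_{x,q}(A(x))=A'(\rho_qx)\big].$$

Residues modulo $D$ are taken in $[D]$.

**Fact 5** ([AS98, ALMSS98, Fei98, Raz98]). *Given a 3SAT formula of size $n\ge2$ and $s\in(0,1/2]$, one can construct a game in deterministic time $n^{O(\log(1/s))}$, with $D,|\Sigma|,|\Sigma'|\le s^{-O(1)}$. Its value is $1$ if the formula is satisfiable, and at most $s$ otherwise.*

We call $s$ the *soundness* of the game. To obtain this form, start with the clause–variable game of Feige's gap version of 3SAT-5, which is $(3,5)$-biregular. Take three copies of each clause and five copies of each variable, and join all copies of adjacent vertices. This preserves the value. The graph is now $15$-regular and bipartite, so it splits into perfect matchings. Finally, apply Raz's theorem with $O(\log(1/s))$ repetitions.

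If $\mathcal A(x)\subseteq\Sigma$ and $\mathcal B(x)\subseteq\Sigma'$ are lists of size at most $\ell$, then

$$\Pr_{x,q}\big[\pi_{x,q}(\mathcal A(x))\cap\mathcal B(\rho_qx)\ne\emptyset\big]\le\ell^2\operatorname{val}(\mathcal G).\tag{1}$$

This follows by choosing an independent uniform label from each nonempty list.

### 3.2 Lifts and levels

Lifts preserve degrees, and a lift of a lift is a lift. Paths and cycles in a lift project to non-backtracking walks. Hence lifting does not decrease girth. Also, two distinct vertices with the same projection are at distance at least the girth of the base graph.

The following lemma uses Margulis's argument [Mar82].

**Lemma 6.** *For every finite simple graph $H$ there is a constant $C$ such that, for every integer $t\ge1$, $H$ has a lift with girth greater than $t$ and at most $C^t$ vertices.*

*Proof.* The group $\mathrm{SL}_2(\mathbb Z)$ contains free groups of every finite rank. Orient the edges of $H$ and assign to them free generators $g_e$ of such a subgroup. For some integer $C_0$, every product of at most $t$ generators and inverses has entries of absolute value at most $C_0^t$. So no nonempty reduced word of length at most $t$ is the identity modulo $Q=C_0^t+2$.

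Take $\Omega=\mathrm{SL}_2(\mathbb Z/Q\mathbb Z)$. For each edge $e=(h\to h')$ and each $w\in\Omega$, join $(h,w)$ to $(h',wg_e)$. A cycle in this lift spells a nonempty reduced word equal to the identity modulo $Q$, so its length exceeds $t$. Finally, $|\Omega|\le Q^4$. ∎

**Standing notation.** Let $d$ be the maximum degree of $B$, and put $g=\lceil4/\varepsilon\rceil$. Fix a lift $H$ of $B$ with girth at least $2g$. Orient its edges, from left to right if $B$ is bipartite, and number them $1,\dots,k$. Put

$$\eta=\frac{\varepsilon}{8k^2}.$$

All constants below may depend on $B$ and $\varepsilon$, and we may assume that $\varepsilon$ is rational.

The graph $G$ will be a lift of $H$, with $N$ vertices. Its edges inherit their orientation from $H$. An edge has *level* $i$ if it lies over edge $i$ of $H$. Each level is a matching.

For an edge set $S$, let $S_{<i}$ and $S_{\le i}$ denote its edges of the indicated levels. Define $G_{<i}$ likewise. Components of an edge set are always taken on the whole vertex set $V(G)$.

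### 3.3 Registers

Fix a game and a level $i$. Suppose that each vertex $v$ of $G$ has a coordinate $x(v)\in X$ such that:

- $x$ is unchanged along edges of level less than $i$;
- each level-$i$ edge $u\to v$ has a query $q$ with $x(v)=\rho_q(x(u))$.

A *register* for this game at level $i$ gives each vertex a pair of variables $(a(v),b(v))\in\Sigma\times\Sigma'$. It imposes the following condition on an edge $u\to v$:

| Level of the edge | Condition |
|---|---|
| less than $i$ | $a(u)=a(v)$ and $b(u)=b(v)$ |
| equal to $i$, with query $q$ | $\pi_{x(u),q}(a(u))=b(v)$ |
| greater than $i$ | none |

Each of our instances consists of a constant number of registers. The label of a vertex specifies its values in all registers. An edge is satisfied if the conditions of all registers hold on it.

**Completeness.** If a game has perfect labelings $A,A'$, then $a(v)=A(x(v))$ and $b(v)=A'(x(v))$ satisfy its register on every edge. All our games come from $\varphi$ by Fact 5. So completeness holds in both reductions.

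**Conversion to Label Cover.** Suppose $B$ is bipartite, so that all tails are on the left. On every edge, each label of the tail has a compatible label of the head. Let a new label of a left vertex consist of an old label together with one compatible label for each neighbor. The new constraint on an edge checks that the head has the label proposed for it.

These constraints are functions from left labels to right labels. The alphabet size is raised to at most the power $d+1$, and satisfiability is preserved. An edge satisfied by a new assignment is also satisfied by the underlying old assignment, so soundness is preserved too.

It remains to construct the graphs and prove soundness.

### 3.4 Two combinatorial lemmas

Call a level-$i$ edge of $S$ a *closing edge of $S$* if it lies on a cycle of $S_{\le i}$. The edges of highest level on any cycle are closing. So deleting all closing edges leaves a forest.

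**Lemma 7 (transitions).** *Let $S\subseteq E(G)$. Let $T_1\subseteq\dots\subseteq T_{k+1}$ be vertex sets such that each $T_i$ is a union of components of $S_{<i}$. Then at most $N/g$ closing edges of $S$ have an endpoint in $T_{i+1}\setminus T_i$, where $i$ denotes the level of the edge.*

*Proof.* Call the endpoints of level-$i$ edges of $G$ the *$i$-ports*. A path in $G_{<i}$ between distinct $i$-ports has length at least $2g-1$. Indeed, it projects to a non-backtracking walk in $H$ that avoids edge $i$. This walk is either closed or joins the two ends of edge $i$, and $H$ has girth at least $2g$.

Let $e$ be a closing edge of level $i$ with an endpoint $v\in T_{i+1}\setminus T_i$. Follow its cycle from $v$, away from $e$, until the next $i$-port. This gives a path in $S_{<i}$ of length at least $2g-1$. Let $P_e$ be the set of its first $g$ vertices. They lie in the $S_{<i}$-component of $v$, so $P_e\subseteq T_{i+1}\setminus T_i$.

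Sets $P_e$ from different levels are therefore disjoint. Two such sets from the same level $i$ are also disjoint, since otherwise distinct $i$-ports would be at distance at most $2g-2$ in $G_{<i}$. So there are at most $N/g$ of these sets. ∎

Suppose now that the vertices are partitioned into *blocks*. For an edge set $F$, define the *weight* $w_F(v)$ to be the fraction of the block of $v$ that lies in the $F$-component of $v$.

**Lemma 8 (heavy vertices).** *For every $\Delta\ge1$ there is $\kappa(\Delta)\in(0,1)$, depending only on $\Delta,d,\eta$, with the following property. Suppose the edges of $F\subseteq E(G)$ join each block to at most $\Delta$ blocks, and let $\gamma\in(0,1)$. Then there is a vertex set $U$ such that:*

1. *$U$ contains every vertex $v$ with $w_F(v)\ge\gamma$;*
2. *the vertices of $U$ in any one block lie in at most $1/(\kappa(\Delta)\gamma)$ components of $F$;*
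3. *at most $\eta N$ edges of $F$ have exactly one endpoint in $U$.*

*Proof.* Put $\alpha=\eta/(2d\Delta)$, $J=\lceil2d/\eta\rceil$ and $\kappa(\Delta)=\alpha^J$. The intervals $[\alpha^{j+1}\gamma,\alpha^j\gamma)$ for $0\le j<J$ are disjoint. One of them, say $[\alpha\theta,\theta)$, contains the weights of at most $N/J$ vertices. Let $U=\{v:w_F(v)\ge\theta\}$. Properties 1 and 2 follow from $\kappa(\Delta)\gamma\le\theta\le\gamma$.

Fix a block $Q$, and consider its vertices of weight less than $\alpha\theta$ that have an $F$-neighbor in $U$. Each lies in a component occupying at least a $\theta$ fraction of a block joined to $Q$. There are at most $\Delta/\theta$ such components, and each contributes at most $\alpha\theta|Q|$ of these vertices. So $Q$ contains at most $\Delta\alpha|Q|$ of them.

Hence at most $N/J+\Delta\alpha N\le\eta N/d$ vertices outside $U$ have an $F$-neighbor in $U$. Property 3 follows. ∎

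## 4. The randomized reduction

### 4.1 Construction

Put $\gamma=3^{-\lceil 4d/\eta\rceil}$. For $i=1,\dots,k$ in order, use Fact 5 to construct a game $\mathcal G_i$, with set $X_i$, degree $D_i$ and soundness $s_i$, where

$$\Delta_i=1+D_1+\dots+D_{i-1},\qquad \ell_i=\frac1{\kappa(\Delta_i)\gamma},\qquad s_i=\frac{\eta}{\ell_i^2}.$$

These numbers are all constants. Let $\mathbf X=X_1\times\dots\times X_k$ and $M=D_1\cdots D_k$, and put

$$V(G)=V(H)\times\mathbf X\times[M].$$

The blocks are the sets $\{h\}\times\{\mathbf x\}\times[M]$.

Choose independent uniform permutations $\sigma_{i,\mathbf x}$ of $[M]$, for $i\in[k]$ and $\mathbf x\in\mathbf X$. Let edge $i$ of $H$ be $h\to h'$. For each $\mathbf x\in\mathbf X$ and $\nu\in[M]$, create an edge *named* $(i,\mathbf x,\nu)$, with query $q=\nu\bmod D_i$:

$$(h,\mathbf x,\nu)\ \longrightarrow\ (h',\mathbf x',\sigma_{i,\mathbf x'}(\nu)).$$

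Here $\mathbf x'$ is obtained from $\mathbf x$ by applying the permutation $\rho_q$ of $\mathcal G_i$ to $x_i$.

The map $(\mathbf x,\nu)\mapsto(\mathbf x',\nu)$ is a bijection, so $G$ is a lift of $H$. For each $i$, install a register $(a_i,b_i)$ for $\mathcal G_i$ at level $i$, using the coordinate $x_i$. The instance has polynomial size and constant alphabet size.

### 4.2 The property supplied by randomness

Let $m=|E(G)|$, and note that $m\le dN$.

**Lemma 9.** *With probability at least $1-e^{-m}$, the following holds for all $F\subseteq E(G)$. If every endpoint $v$ of an edge of $F$ has $w_F(v)<\gamma$, then $F$ becomes a forest after deleting at most $\eta N$ edges.*

*Proof.* First let the $\sigma_{i,\mathbf x}$ be independent uniform *functions*. Then each named edge has a fixed tail and an independent head, uniform in a fixed block.

Suppose $F$ violates the statement. Let $F_0$ be a spanning forest of $F$, and put $R=F\setminus F_0$. Then $|R|>\eta N$. Moreover, the head $v$ of each edge of $R$ lies in the $F_0$-component of its tail and satisfies $w_{F_0}(v)<\gamma$.

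There are at most $3^m$ pairs $(F_0,R)$ of disjoint sets of names. Fix one, and expose the heads of the edges of $F_0$. The edges of $R$ then satisfy the condition above independently, each with probability at most $\gamma$. So a violation has probability at most $3^m\gamma^{\eta N}\le 3^me^{-4m}$.

There are $m/M$ random functions. They are all permutations with probability $(M!/M^M)^{m/M}\ge e^{-m}$. Conditioned on this event, a violation has probability at most $(3e)^me^{-4m}\le e^{-m}$. ∎

The permutations can be sampled with fair coins up to negligible statistical error, so the property holds with probability at least $2/3$.

### 4.3 Soundness

Assume that $\varphi$ is unsatisfiable and that the property in Lemma 9 holds. Fix an assignment, and let $S$ be its set of satisfied edges.

For each $i$, apply Lemma 8 to $F=S_{<i}$ with parameters $\Delta_i$ and $\gamma$, and call the resulting set $U_i$. The hypothesis holds because level $j$ joins each block to at most $D_j$ blocks. For each $i$, mark three sets of edges.

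**(i)** Mark the edges of $S_{<i}$ with exactly one endpoint in $U_i$. There are at most $\eta N$.

**(ii)** Let $F$ be the set of edges of $S_{<i}$ with both endpoints outside $U_i$. These endpoints satisfy $w_F\le w_{S_{<i}}<\gamma$. By Lemma 9, we can mark at most $\eta N$ edges whose deletion makes $F$ a forest.

**(iii)** Mark the level-$i$ edges of $S$ with both endpoints in $U_i$.

To count the edges in (iii), let edge $i$ of $H$ be $h\to h'$, and fix all coordinates of $\mathbf x$ except $x_i$. Let $\mathcal A(x_i)$ be the set of values of $a_i$ on the vertices of $U_i$ in block $(h,\mathbf x)$. Let $\mathcal B(x_i)$ be the set of values of $b_i$ on the vertices of $U_i$ in block $(h',\mathbf x)$.

Both $a_i$ and $b_i$ are constant on components of $S_{<i}$, so these lists have size at most $\ell_i$. For uniform $(x_i,\nu)$, the pair $(x_i,q)$ is uniform. By (1), at most an $\ell_i^2s_i=\eta$ fraction of the level-$i$ edges are marked in (iii). This is at most $\eta N$ edges.

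Delete all marked edges from $S$, and call the result $S'$. For $1\le i\le k+1$, let $T_i$ be the union of the components of $S'_{<i}$ that contain a cycle. These sets are nested. By (i) and (ii), $T_i\subseteq U_i$ for $i\le k$.

A closing edge of $S'$ of level $i$ has both endpoints in $T_{i+1}$. By (iii), one of its endpoints is outside $U_i$, and hence outside $T_i$. By Lemma 7, $S'$ has at most $N/g$ closing edges.

Thus $S$ becomes a forest after deleting at most $3k\eta N+N/g\le\varepsilon N$ edges. This proves Theorem 2(a). ∎

## 5. The deterministic reduction

We have no explicit construction with the property in Lemma 9. Instead, we force components to be large compared with one designated coordinate of the vertex set. The resulting lists have super-constant size. That size does not depend on the designated coordinate, so we can choose a game with small enough soundness first and choose the coordinate afterwards.

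### 5.1 A labeled graph of constant size, and expanders

A *$t$-walk* is a walk with $t$ vertices, counted with repetition.

**Lemma 10.** *There is $\beta\in(0,1)$, depending only on $H$ and $\eta$, with the following property. For every nonempty finite set $\Lambda$, there are an integer $t\ge2$, a lift $H'$ of $H$ with girth greater than $t+1$, and a labeling $E(H')\to\Lambda$ such that:*

> $(*)$ *For every $t$-walk and every $Z\subseteq\Lambda$ with $|Z|\le\beta|\Lambda|$, at most $\eta t/3$ of the edges incident with vertices of the walk have labels in $Z$.*

*Proof.* Take $H'$ from Lemma 6, with at most $C^{t+1}$ vertices. Label its edges independently and uniformly. There are at most $C^{t+1}d^t$ $t$-walks, each incident with at most $dt$ edges. So $(*)$ fails with probability at most

$$C^{t+1}d^t\cdot2^{|\Lambda|}\cdot2^{dt}\beta^{\eta t/3}.$$

Choose a rational $\beta$ with $Cd\,2^d\beta^{\eta/3}\le1/2$. Then choose $t\ge 2$ with $C\,2^{|\Lambda|-t}<1$. ∎

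Let $G$ be a lift of $H'$, with edge labels inherited from $H'$. Then $(*)$ also holds in $G$. Indeed, the endpoints of the edges incident with a $t$-walk are at pairwise distance at most $t+1$, so these edges have distinct projections.

**Lemma 11.** *Let $K$ be a connected subgraph of $G$ with $|V(K)|\ge t$. Let $R$ be a set of edges of $G$, each assigned to one of its endpoints in $K$. Suppose that, for every $t$-walk in $K$, the edges assigned to its vertices use at most $\beta|\Lambda|$ labels. Then $|R|\le\eta|V(K)|$.*

*Proof.* Walk around a spanning tree of $K$, and cut this walk into $t$-walks, extending the last one if necessary. This covers $V(K)$ by at most $\lceil2|V(K)|/t\rceil\le3|V(K)|/t$ walks. Apply $(*)$ to each. ∎

We also use explicit expanders. The next fact follows by taking a fixed power of the Margulis–Gabber–Galil graph; see [HLW06, Section 8].

**Fact 12.** *For every $\mu\in(0,1)$ there is an integer $z_0$ with the following property. Given an integer $w\ge1$, one can construct in time polynomial in $w$ permutations $\tau_1,\dots,\tau_{z_0}$ of $[w^2]$ whose average permutation matrix has operator norm at most $\mu$ on vectors with sum zero.*

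Fix the constants in the following order. Take $\beta$ from Lemma 10, and put $\mu=\beta/4$ and $r=\lceil1/\beta\rceil$. Take $z_0$ from Fact 12, and put

$$Y=[z_0]^r,\qquad\Lambda=[r]\times Y.$$

Finally, take $t$, $H'$ and the labeling from Lemma 10. Write the label of an edge $e$ as $(c(e),z(e))$. All these objects have constant size.

For a set $\Xi=[w^2]^r$ and $z\in Y$, let $\tau_z$ be the permutation of $\Xi$ that applies $\tau_{z_1},\dots,\tau_{z_r}$ entry by entry. Regard each pair $(\xi,z)$ as an *arc* from $\xi$ to $\tau_z\xi$.

**Lemma 13.** *Let $A\subseteq\Xi$ with $|A|\le\mu|\Xi|$. Each arc with both ends in $A$ can be assigned to one of its ends so that every element receives at most $\beta|Y|$ arcs.*

*Proof.* The average matrix of the $\tau_z$ is a tensor power of the matrix in Fact 12. So it also has norm at most $\mu$ on vectors with sum zero. The number of arcs inside $A$ is therefore at most

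$$|Y|\left(\frac{|A|^2}{|\Xi|}+\mu|A|\right)\le2\mu|Y||A|.$$

If $A$ is nonempty, some element is incident with at most $4\mu|Y|=\beta|Y|$ of these arcs. Assign them to it, remove it from $A$, and continue by induction. ∎

### 5.2 Construction

A vertex of $G$ consists of a vertex of $H'$, coordinates $\xi_j\in\Xi_j$ for $1\le j\le k$, and coordinates $x_{ij}\in X_{ij}$ for $1\le j<i\le k$. Order the coordinates as

$$\xi_1,\ x_{21},\dots,x_{k1},\quad \xi_2,\ x_{32},\dots,x_{k2},\quad\dots,\quad\xi_k.$$

Let $L_{ij}$ be $|V(H')|$ times the product of the sizes of the ranges of all coordinates preceding $x_{ij}$, **omitting $\xi_j$**. Put $\kappa=\kappa(2|E(H')|)$, as in Lemma 8.

For $j=1,\dots,k$ in order, choose the ranges as follows.

1. For $i=j+1,\dots,k$ in order, use Fact 5 to construct a game $\mathcal G_{ij}$, with set $X_{ij}$, degree $D_{ij}$ and soundness $s_{ij}$, where
$$\ell_{ij}=\frac{L_{ij}}{\kappa\mu},\qquad s_{ij}=\frac{\eta}{t\,d^t\,\ell_{ij}^2}.$$
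2. Put $w_j=\prod_{i>j}D_{ij}$ and $\Xi_j=[w_j^2]^r$.

This is not circular, because $L_{ij}$ does not involve $|\Xi_j|$.

Let $e=(h\to h')$ be an edge of $H'$ of level $i$. Join each vertex over $h$ to the vertex over $h'$ obtained by the following changes:

- Replace $\xi_i$ by $\tau_{z(e)}\xi_i$.
- For each $j<i$, replace $x_{ij}$ by $\rho_q(x_{ij})$. Here $\rho_q$ is the permutation of $\mathcal G_{ij}$ with query $q=\xi_j[c(e)]\bmod D_{ij}$, and $\xi_j[c]$ denotes entry $c$ of $\xi_j$.

This map is a bijection, since the coordinates $\xi_j$ with $j<i$ do not change. So $G$ is a lift of $H'$. The coordinate $x_{ij}$ changes only at level $i$. For each $j<i$, install a register $(a_{ij},b_{ij})$ for $\mathcal G_{ij}$ at level $i$, using that coordinate.

Fix $j<i$, and let $\omega(v)$ be the tuple of coordinates of $v$ that come after $x_{ij}$. An *$(i,j)$-block* is the set of vertices with a given value of $(x_{ij},\omega)$. Each such block has $L_{ij}|\Xi_j|$ vertices. We need three observations.

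**(O1)** Edges of level at most $j$ stay within an $(i,j)$-block. They change only coordinates preceding $x_{ij}$.

**(O2)** Along an edge of level at most $i$, the tuple $\omega$ changes by a permutation that depends only on the projection of the edge to $H'$. Indeed, the coordinates $x_{i'j}$ with $i'>i$ do not change. For $j'>j$, a change in $x_{i'j'}$ is controlled by $\xi_{j'}$, which is itself part of $\omega$. In particular, $G_{<i}$ joins each $(i,j)$-block to at most $2|E(H')|$ blocks.

**(O3)** Along any edge, each entry of $\xi_j$ changes by its own permutation of $[w_j^2]$. These permutations depend only on the projection of the edge to $H'$.

### 5.3 Soundness

Assume that $\varphi$ is unsatisfiable. Fix an assignment, and let $S$ be its set of satisfied edges.

Call a component *large* if it has at least $t$ vertices. Call a vertex *$j$-huge* if its component in $S_{\le j}$ has more than $\mu|\Xi_j|$ vertices. We mark edges in three steps. All three steps, and the term $j$-huge, refer to the original set $S$.

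**Step 1.** *For each $j$, mark the level-$j$ edges of $S$ whose endpoints both lie in large components of $S_{<j}$ and are not $j$-huge. There are at most $\eta N$ such edges for each $j$.*

Consider a component of $S_{\le j}$ with at most $\mu|\Xi_j|$ vertices. Let $A$ be the set of values of $\xi_j$ on it, and apply Lemma 13 to $A$. A marked level-$j$ edge $f=(u\to v)$ in this component gives an arc $(\xi_j(u),z(f))$ from $\xi_j(u)$ to $\xi_j(v)$. Assign $f$ to an endpoint whose $\xi_j$-value received this arc.

The coordinate $\xi_j$ is constant on each component $K$ of $S_{<j}$. So the edges assigned to vertices of $K$ use at most $\beta|Y|$ values of $z$, and hence at most $\beta|\Lambda|$ labels. Only large components $K$ receive edges. By Lemma 11, each receives at most $\eta|V(K)|$. Summing over $K$ proves the bound.

**Step 2.** *For each $j<i$, apply Lemma 8 to $F=S_{<i}$, with the $(i,j)$-blocks and $\gamma=\mu/L_{ij}$. Call the resulting set $U_{ij}$. Mark the at most $\eta N$ edges of $S_{<i}$ with exactly one endpoint in $U_{ij}$.*

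The lemma applies with $\Delta=2|E(H')|$, by (O2). By (O1), a $j$-huge vertex has weight at least $\mu/L_{ij}$, so it belongs to $U_{ij}$. Since $a_{ij}$ is constant on components of $S_{<i}$, it takes at most $\ell_{ij}$ values on the vertices of $U_{ij}$ in any one block.

**Step 3.** *For each $j<i$, let $R_{ij}$ be the set of level-$i$ edges of $S$ with tail in $U_{ij}$. Mark those whose head lies in a large component of $S_{<i}$. There are at most $2\eta N$ such edges for each pair $(i,j)$.*

Call $f\in R_{ij}$ *paired* if there is $f'\in R_{ij}$ with $c(f')\ne c(f)$ such that the heads of $f$ and $f'$ are joined by a walk in $S_{<i}$ with at most $t$ vertices.

We first count the paired edges. Fix the projection of the connecting walk to $H'$. There are at most $|V(H')|\,t\,d^t$ choices. The choice determines the projections $e,e'$ of $f,f'$, and we may assume $c(e)\ne c(e')$.

The walk has $N/|V(H')|$ lifts, one for each possible starting vertex $v$. Choose $v$ uniformly, and let $v'$ be the last vertex of the lifted walk. Let $u\to v$ and $u'\to v'$ be the level-$i$ edges at its ends, and let $q,q'$ be their queries in $\mathcal G_{ij}$. Put $y=x_{ij}(v)=x_{ij}(v')$.

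By (O3), $q$ is a function of entry $c(e)$ of $\xi_j(v)$, and $q'$ is a function of entry $c(e')$. Each query is uniform, because $D_{ij}$ divides $w_j^2$. Since $c(e)\ne c(e')$, the four variables $\omega(v),y,q,q'$ are independent and uniform.

Condition on $\omega(v)$ and $q'$. By (O2), this fixes $\omega(u)$ and $\omega(u')$. For $x\in X_{ij}$, let $\mathcal A(x)$ be the set of values of $a_{ij}$ on the vertices of $U_{ij}$ in block $(x,\omega(u))$. Define $\mathcal A'(x)$ in the same way using block $(x,\omega(u'))$. Put

$$\mathcal B(y)=\pi_{x',q'}(\mathcal A'(x')),\qquad\text{where }x'=\rho_{q'}^{-1}(y).$$

All these lists have size at most $\ell_{ij}$, and they do not depend on $q$.

Let $x=x_{ij}(u)=\rho_q^{-1}(y)$. The pair $(x,q)$ is uniform. If the lifted walk lies in $S_{<i}$ and both end edges lie in $R_{ij}$, then

$$a_{ij}(u)\in\mathcal A(x)\qquad\text{and}\qquad\pi_{x,q}(a_{ij}(u))=b_{ij}(v)=b_{ij}(v')\in\mathcal B(\rho_qx).$$

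By (1), this has probability at most $\ell_{ij}^2s_{ij}$. Summing over the projected walks, the number of paired edges is at most

$$N\,t\,d^t\,\ell_{ij}^2s_{ij}=\eta N.$$

Now assign each unpaired edge of $R_{ij}$ to its head. On any $t$-walk in $S_{<i}$, all assigned edges have the same value of $c$. So they use at most $|\Lambda|/r\le\beta|\Lambda|$ labels. By Lemma 11, at most $\eta N$ unpaired edges have their head in a large component of $S_{<i}$. This proves the bound in Step 3.

**Counting the remaining cycles.** Delete all marked edges from $S$, and call the result $S'$. The number of deleted edges is at most $\big(k+3\binom k2\big)\eta N\le2k^2\eta N$.

For $1\le i\le k+1$, define:

- $T_i$, the union of the large components of $S'_{<i}$;
- $T'_i$, the union of the components of $S'_{<i}$ that contain a $j$-huge vertex for some $j<i$.

Both sequences are nested. We claim that every closing edge $f=(u\to v)$ of $S'$, of level $i$, has an endpoint in $T_{i+1}\setminus T_i$ or in $T'_{i+1}\setminus T'_i$. Suppose that $f$ does not.

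1. The girth of $G$ exceeds $t$, so $u,v\in T_{i+1}$. Hence $u,v\in T_i$. In particular, both lie in large components of $S_{<i}$.
2. Since $f$ was not marked in Step 1, its endpoints are $i$-huge. So $u\in T'_{i+1}$, and hence $u\in T'_i$.
3. Thus $u$ is connected in $S'_{<i}$ to a $j$-huge vertex, for some $j<i$. That vertex lies in $U_{ij}$. By Step 2, no edge of $S'_{<i}$ leaves $U_{ij}$. So $u\in U_{ij}$.
4. Now $f\in R_{ij}$, and its head lies in a large component of $S_{<i}$. So $f$ was marked in Step 3, a contradiction.

Applying Lemma 7 to both sequences shows that $S'$ has at most $2N/g$ closing edges. Thus $S$ becomes a forest after deleting at most $2k^2\eta N+2N/g\le\varepsilon N$ edges.

### 5.4 Running time

At any stage of the construction, let $P$ be $|V(H')|$ times the product of the sizes of the ranges chosen so far. The next game has soundness $\Omega(P^{-2})$. By Fact 5, it is constructed in time $n^{O(\log P)}$, and its degree and alphabet sizes are $P^{O(1)}$. Each new set $\Xi_j$ also has size $P^{O(1)}$.

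So each of the at most $k^2$ choices multiplies $\log P$ by $O(\log n)$. The total time, including writing down all constraints, is $2^{O((\log n)^{k^2})}$. This proves Theorem 2(b). ∎

**Remark.** The soundness proof in this section uses no bound on the degrees or alphabets of the games. Suppose that games with perfect completeness and soundness $s$ can be constructed deterministically in time polynomial in $n/s$. This is a form of the Projection Games Conjecture [Mos15]. Then each stage above takes polynomial time, and the lower bounds in Theorem 1 and Corollary 3 hold for deterministic polynomial-time algorithms under $\mathsf P\ne\mathsf{NP}$, with alphabets of polynomial size.
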